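# Sub-power-law dilution of wave packets in disordered nonlinear lattices of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We analyze the long-time fate of wave packets in the disordered Klein-Gordon lattice and the disordered discrete nonlinear Schrödinger equation, at fixed harmonic coupling and arbitrary nonlinearity. The only assumption is exponential localization of the linear lattice, which is known in one dimension and, for strong disorder, in every dimension. For both models we prove that (a) almost surely, the peak density of every compact excitation eventually stays above $\exp[-C(\ln t)^{2/3}(\ln\ln t)^{1/3}]$, so its participation number $P$ grows more slowly than any power of $t$, (b) the second moment $m_2$ can grow as a power of $t$ only if densities $t^{-o(1)}$ reach power-law distances, and (c) a packet of small density $n$ stays confined for a time longer than any power of $1/n$. Hence the two-dimensional weak and strong chaos scenarios, $m_2\sim P\sim t^{1/5}$ and $t^{1/3}$, cannot be asymptotic. The main new tool is a bound on all small denominators of the Anderson model, valid in any dimension.

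## I. Introduction

Disorder can localize all normal modes of a linear lattice and thereby stop the propagation of waves [1]. Nonlinearity couples these modes. Simulations of the disordered Klein-Gordon (DKG) lattice and the disordered discrete nonlinear Schrödinger equation (DDNLS) show that wave packets then spread subdiffusively [2].

The theory of [3] assigns to a packet in $d$ dimensions a density $n\sim m_2^{-d/2}\sim1/P$ and a diffusion coefficient $D\sim n^4$ (weak chaos) or $D\sim n^2$ (strong chaos). This gives $m_2\propto t^{a_m}$ with $a_m=1/(1+2d)$ or $1/(1+d)$, and the first law is predicted to be asymptotic. Many Manda, Senyange and Skokos [4] observed both exponents for $d=2$, in both models, in simulations reaching $t\approx10^6$–$10^8$. Other, nonrigorous, arguments predict that spreading eventually becomes slower than any power [5,6].

Rigorous work has not decided the matter for these models. The bound of [7] requires a nonlinearity that decays in space. The long-time localization theorems of [8,9] treat the harmonic coupling as a small parameter together with the nonlinearity. This *atomic limit* does not describe a spreading packet, whose nonlinearity weakens while the coupling stays fixed.

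The closest result is due to De Roeck, Giacomin, Hannani and Huveneers [10]. For one-dimensional chains *without harmonic coupling* they proved that the peak density eventually exceeds $\exp[-2(\ln t)^{3/4}]$. At fixed coupling, De Roeck, Huveneers and Prośniak [11] bounded transport in the DKG chain at positive temperature.

The obstacle at fixed coupling is the control of integer combinations of correlated mode frequencies. The estimate of [11] uses the square root relating DKG frequencies to eigenvalues and does not apply to the DDNLS. Other results concern pairs of eigenvalues [12] or special quasiperiodic solutions in one dimension [13]. Long-time localization of the DDNLS beyond the atomic limit is listed as open in [9].

Here we remove this obstacle and treat the two models of [4] in every dimension. We also lower the exponent $3/4$ of [10] to $2/3$, up to an iterated logarithm. Nonresonant barriers are borrowed from [7,8], the use of time reversal to remove resonant terms from [10,11], and the stopping-time argument from [10]. The main new ingredient is Proposition 1.

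Section II introduces the models and the known facts we use. Section III states and proves the results, and Sec. IV discusses their meaning and limits.

## II. Models and Analytical Aspects

Distances on $\mathbb Z^d$ are measured in the norm $|x|=\max_i|x_i|$, and $y\sim x$ denotes the $2d$ nearest neighbors of $x$. The variables $V_x$ are independent and uniform on $[-W/2,W/2]$. The Anderson operator is
$$(h\psi)_x=V_x\psi_x-\sum_{y\sim x}\psi_y .$$

The DKG Hamiltonian is $H_K=\sum_xe_x$, with energy density
$$e_x=\frac{p_x^2}{2}+\Big(1+\frac{V_x}{W}\Big)\frac{q_x^2}{2}+\frac{q_x^4}{4}+\frac1{4W}\sum_{y\sim x}(q_x-q_y)^2. \tag{1}$$
The DDNLS and its norm density are
$$i\dot\psi_x=(h\psi)_x+\beta|\psi_x|^2\psi_x,\qquad e_x=|\psi_x|^2. \tag{2}$$
For $d=2$ these are the systems of [4] on the infinite lattice. Both conserve $\mathcal E=\sum_xe_x$, so solutions exist in $\ell^2$ for all times.

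With $\xi_x=e_x/\mathcal E$ and $\bar x=\sum_xx\,\xi_x$, the peak density, participation number and second moment are
$$M=\max_xe_x,\qquad P=\Big(\sum_x\xi_x^2\Big)^{-1},\qquad m_2=\sum_x\|x-\bar x\|_2^2\,\xi_x .$$

For finite $A\subset\mathbb Z^d$, let $h_A$ be the restriction of $h$ to $A$. Its eigenvalues $E_\alpha$ are labeled in increasing order, and its real orthonormal eigenvectors $\varphi_\alpha$ are called modes. The mode frequencies are $\omega_\alpha=F(E_\alpha)$, where
$$F(E)=E\ \ \text{(DDNLS)},\qquad F(E)=\sqrt{1+(2d+E)/W}\ \ \text{(DKG)}.$$
All spectra lie in $[-2d-W/2,\,2d+W/2]$. On this interval $F$ is smooth and $F'>0$.

We write $C,c$ for positive constants that may change from line to line. Our standing assumption concerns only the linear lattice: for all finite $A$ and $x,y\in A$,
$$\mathbb E\sum_\alpha|\varphi_\alpha(x)\varphi_\alpha(y)|\le Ce^{-c|x-y|}. \tag{L}$$
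This is a theorem for $d=1$ and every $W>0$ [14], and for every $d$ when $W\ge W_0(d)$ [15].

We also use Minami's estimate [16], which holds for every $W$, finite $A$ and interval $I$:
$$\mathbb P(h_A\text{ has at least two eigenvalues in }I)\le(\pi|I||A|/W)^2. \tag{3}$$

Call a solution *$T$-admissible* if $e_x(0)\le T$ for all $x$ and $e_x(0)=0$ for $|x|>T$. In both models $|\dot e_x|\le C\sum_{y\sim x}(e_x+e_y)$. For the DKG this follows from $\dot e_x=(2W)^{-1}\sum_{y\sim x}(q_y-q_x)(p_x+p_y)$. Apply Gronwall's inequality to $\sum_xe^{\min(|x|,j)}e_x$ and let $j\to\infty$. For admissible solutions this gives $\sum_xe^{|x|}e_x(t)\le e^{CT}$ on $[0,T]$. Hence, for large $T$,
$$\sum_{|x|>T^2}|x|^2e_x(t)\le e^{-T},\qquad 0\le t\le T. \tag{4}$$

## III. Results

Define
$$\Phi(T)=(\ln T)^{2/3}(\ln\ln T)^{1/3},\qquad \rho_T=e^{-K\Phi(T)},\qquad K=7000\,d^2 .$$
The threshold $\rho_T$ decays more slowly than any power of $T$.

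**Theorem.** *Assume (L) and consider either model. For every $T\ge T_0(d,W,\beta)$ there is a set $\mathcal G_T$ of disorder realizations, of probability at least $1-e^{-(\ln T)^2}$, on which every $T$-admissible solution has the following properties.*

*(i) If $M(t')\le\rho_T^2$ for one $t'\in[0,T]$, then $M(t)<\rho_T$ for all $t\in[0,T]$.*

*(ii) Let $\mathcal H_T$ be the set of sites with $e_x(0)>0$ or $\max_{0\le t\le T}e_x(t)>\rho_T$. Then $e_x(t)\le T^{-9d}$ whenever $0\le t\le T$ and $\operatorname{dist}(x,\mathcal H_T)>(\ln T)^7$.*

We first draw the consequences for spreading. Let $X_T=\max\{|x|:x\in\mathcal H_T\}$. Since $m_2\le d\sum_x|x|^2\xi_x$, part (ii) and Eq. (4) give, whenever $\mathcal E\ge1/T$,
$$m_2(t)\le d\,\big[X_T+(\ln T)^7\big]^2+1,\qquad 0\le t\le T. \tag{5}$$

**Corollary 1.** *Almost surely, every nonzero finitely supported initial condition, of any energy, satisfies for all large $t$*
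$$\max_x\xi_x(t)\ge e^{-3K\Phi(t)},\qquad P(t)\le e^{6K\Phi(t)} .$$

*Proof.* By the Borel-Cantelli lemma, $\mathcal G_T$ almost surely holds for all large integers $T$. Take $T=\lceil t\rceil$. For large $t$ the solution is admissible and $M(0)>\rho_T$, so (i) gives $M(t)>\rho_T^2$. Finally, $P\le(\max_x\xi_x)^{-2}$. ∎

**Corollary 2.** *Almost surely, the following holds for the same initial conditions. If $m_2(t)\ge t^a$, with $a>0$, at a sufficiently large time $t$, then some site with $|x|\ge t^{a/2}/(2\sqrt d)$ has reached a density above $\rho_{\lceil t\rceil}$ by time $\lceil t\rceil$. Moreover,*
$$m_2(t)\le e^{7K\Phi(t)/\sigma}\quad\text{for all large }t$$
*if, for some $\sigma>0$, either $P(t)\ge c\,m_2(t)^\sigma$ for large $t$, or $\sup_te_x(t)\le C(1+|x|)^{-\sigma}$ for all $x$.*

*Proof.* The first claim follows from (5). Under the first condition, use Corollary 1. Under the second, $X_T\le(C/\rho_T)^{1/\sigma}$ for large $T$, and (5) applies. ∎

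The first condition, with $\sigma=d/2$, is part of the theory of [3]. The second also covers packets that leave a self-trapped core behind. The next bound on $m_2$ needs no such condition.

**Corollary 3.** *For small $n$ let*
$$T_n=\exp\Big[(3K)^{-3/2}\big(\ln\tfrac1n\big)^{3/2}\big(\ln\ln\tfrac1n\big)^{-1/2}\Big].$$
*On $\mathcal G_{T_n}$, every packet with $M(0)\le n$, $\mathcal E\ge1/T_n$ and initial density supported in $|x|\le X\le T_n$ satisfies*
$$m_2(t)\le d\big[X+(\ln\tfrac1n)^{11}\big]^2+1,\qquad0\le t\le T_n .$$

*Proof.* Since $\ln\ln T_n\le\frac32\ln\ln\frac1n$, we have $2K\Phi(T_n)\le\ln\frac1n$, that is, $n\le\rho_{T_n}^2$. By (i), $\mathcal H_{T_n}$ is the initial support. Now use (5). ∎

By the rescaling $\psi\to\sqrt{|\beta|}\,\psi$, Corollary 3 also applies to a fixed DDNLS packet as $\beta\to0$ at fixed coupling.

The proof of the Theorem has two parts: a bound on small denominators, and the construction of barriers.

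### Small denominators

The following estimate does not use (L).

**Proposition 1.** *Let $|A|\le N$, $2\le k\le N$ and $\kappa=N^{-13dk^2}$. Call a mode of $h_A$ interior if $|\varphi_\alpha|\le\kappa$ at all sites within distance $5$ of the complement of $A$. For $N\ge N_0$, with probability at least $1-C/N$,*
$$\Big|\sum_\alpha\nu_\alpha\omega_\alpha\Big|\ge\kappa^4 \tag{6}$$
*for every integer vector $\nu$ supported on interior modes with $0<\sum_\alpha|\nu_\alpha|\le k$. Here $N_0$ and $C$ depend only on $d$ and $W$.*

The idea is to vary the potential at one site where all the modes involved are small. Each eigenvalue then moves, to high accuracy, as a Möbius function of that potential. These functions have distinct poles, so they cannot cancel.

*Proof.* Put $s=N^{-3}$. Cover the spectrum by $C/s$ half-overlapping intervals of length $2s$. By (3), the event $\mathcal S$ that all eigenvalue gaps are at least $s$ has probability at least $1-C/N$.

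*Step 1: the Green function at two energies.* Let $y\in A$, and suppose that the set $Y$ of its neighbors lies in $A$. Write $G(z)=(h_A-z)^{-1}(y,y)$. Fix the potential outside $Y$. Fix also $z,z'$ in the open upper half-plane, of modulus at most $2d+W+1$, with $|z-z'|\ge s/2$. We claim that
$$\mathbb P\big(|G(z)-G(z')|<cN^{-28d-3}\big)\le CN^{-4}. \tag{7}$$

Let the variables $V_x$, $x\in Y$, range over the closed lower half-plane. The matrices $h_A-z$ and $h_A-z'$ stay invertible, because their imaginary parts are negative definite. By Cramer's rule, $f=G(z)-G(z')$ is in each variable a ratio of polynomials of degree at most two. All zeros of the denominator lie in the upper half-plane.

First set all $2d$ variables equal to $-iZ$, with $Z=16d/s$. The Schur formula gives
$$1/G(z)=V_y-z-\Sigma(z),\qquad\Sigma(z)=\langle\mathbf 1_Y,\chi\rangle,\qquad\chi=(h_{A\setminus\{y\}}-z)^{-1}\mathbf 1_Y .$$
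Taking the imaginary part of $\langle\chi,(h_{A\setminus\{y\}}-z)\chi\rangle$ yields
$$Z\|\chi|_Y\|^2\le|\Sigma|\le\sqrt{2d}\,\|\chi|_Y\|.$$
Hence $|\Sigma|\le2d/Z=s/8$. It follows that $|1/G(z)-1/G(z')|\ge s/4$ and $|1/G|\le C$, so $|f|\ge cs$.

Now replace $-iZ$ by the true value $v$, one variable at a time. Let $\theta=N^{-4}$.

- A zero $a$ of the numerator with $|v-a|\ge\theta$ satisfies $|-iZ-a|\le C(Z/\theta)|v-a|$.
- A zero $a$ of the denominator has $|-iZ-a|\ge Z$, so $|v-a|\le C|-iZ-a|$.

Thus each replacement multiplies $|f|$ by at least $c(\theta/Z)^2$, except with conditional probability at most $4\theta/W$. After $2d$ replacements $|f|\ge cs(\theta s)^{4d}$, which proves (7).

*Step 2: distinct poles.* Say that mode $\alpha$ is *quiet at $y$* if $y$ and its neighbors lie in $A$ and $|\varphi_\alpha|\le\kappa$ on these sites. Put
$$w_\alpha=\varphi_\alpha(y)^2,\qquad g_\alpha(E)=\sum_{\gamma\ne\alpha}\frac{w_\gamma}{E_\gamma-E},\qquad g_\alpha=g_\alpha(E_\alpha).$$

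The eigenvalues of $h_{A\setminus Y}$ do not depend on the potential in $Y$. For every $y$ as in Step 1 and every pair $\tilde E,\tilde E'$ of them at distance at least $s/2$, apply (7) with $z=\tilde E+i\kappa$ and $z'=\tilde E'+i\kappa$. There are at most $N^3$ choices. So the event $\mathcal S'$ that $\mathcal S$ holds and none of these exceptions occurs has probability at least $1-C/N$.

Suppose that $\mathcal S'$ holds and $\alpha$ is quiet at $y$. The restriction of $\varphi_\alpha$ to $A\setminus Y$ has norm at least $1/2$ and solves the eigenvalue equation there up to an error $C\kappa$. Hence $h_{A\setminus Y}$ has an eigenvalue $\tilde E$ within $C\kappa$ of $E_\alpha$. Since $G(z)=w_\alpha/(E_\alpha-z)+g_\alpha(z)$ and $w_\alpha\le\kappa^2$,
$$|G(\tilde E+i\kappa)-g_\alpha|\le\kappa+C\kappa/s^2 .$$
Two distinct quiet modes give values of $\tilde E$ at least $s/2$ apart. As $\kappa\le N^{-52d}$, we conclude that on $\mathcal S'$
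$$|g_\alpha-g_\gamma|\ge\tau:=N^{-28d-4}\quad\text{whenever }\alpha\ne\gamma\text{ are quiet at }y. \tag{8}$$

*Step 3: a probe site.* For every nonempty set $J$ of interior modes there is a site $y$ such that
$$\text{all }\alpha\in J\text{ are quiet at }y,\qquad w_{\alpha_*}\ge c\kappa^2\ \text{ for some }\alpha_*\in J. \tag{9}$$

This follows from the familiar cone property of lattice eigenfunctions (see [17]). Among the sites where some mode of $J$ exceeds $\kappa$ in modulus, choose $x$ with the largest first coordinate, and call that mode $\alpha_*$. Such sites exist because $\kappa<N^{-1/2}$. All sites within distance $5$ of $x$ lie in $A$.

The eigenvalue equation at $x+(1,0,\dots,0)$ gives a site $x'$ with $|x'-x|\le2$, $x'_1\ge x_1+1$ and $|\varphi_{\alpha_*}(x')|\ge\kappa/(W+4d)$. Repeating the argument from $x'$ gives $y$ with $|y-x|\le4$, $y_1\ge x_1+2$ and $|\varphi_{\alpha_*}(y)|\ge\kappa/(W+4d)^2$. The site $y$ and its neighbors have first coordinate larger than $x_1$, which proves (9).

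*Step 4: variation of one potential.* Fix a site $y$ and a vector $\nu$ with support $J$, and write $\Omega=\sum_\alpha\nu_\alpha\omega_\alpha$. Let $\mathcal B$ be the event that $\mathcal S'$ and (9) hold and $|\Omega|<\kappa^4$.

Freeze all potentials except $V_y$, and divide its range into at most $C/s$ intervals of length at most $s/4$. In an interval that meets $\mathcal B$, choose a value $v_0$ for which $\mathcal B$ holds. Write $V_y=v_0+u$, with $|u|\le s/4$. Below, $E_\alpha$, $w_\alpha$ and $g_\alpha$ refer to $u=0$.

The shift $\Delta_\alpha$ of the eigenvalue $E_\alpha$ obeys $|\Delta_\alpha|\le|u|$. The determinant formula for a rank-one perturbation gives
$$\Delta_\alpha\,[1+u\,g_\alpha(E_\alpha+\Delta_\alpha)]=u\,w_\alpha .$$
The gap condition and $\sum_\gamma w_\gamma=1$ imply $|u\,g_\alpha(E_\alpha+\Delta_\alpha)|\le1/3$. Hence $|\Delta_\alpha|\le sw_\alpha$ and $|g_\alpha(E_\alpha+\Delta_\alpha)-g_\alpha|\le2w_\alpha/s$. Therefore
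$$\Delta_\alpha=\frac{uw_\alpha}{1+ug_\alpha}+O(w_\alpha^2).$$
With $b_\alpha=\nu_\alpha F'(E_\alpha)w_\alpha$, Taylor's formula gives
$$\Omega(u)-\Omega(0)=\sum_{\alpha\in J}\frac{b_\alpha u}{1+ug_\alpha}+O(k\kappa^4).$$
So every $u$ in our interval for which $\mathcal B$ holds satisfies
$$|u\,p(u)|\le Ck2^k\kappa^4,\qquad p(u)=\sum_{\alpha\in J}b_\alpha\prod_{\gamma\in J\setminus\{\alpha\}}(1+ug_\gamma). \tag{10}$$

The reversed polynomial $\sum_\alpha b_\alpha\prod_{\gamma\ne\alpha}(z+g_\gamma)$ has the same coefficients as $p$. At $z=-g_{\alpha_*}$ only one term survives, and by (8) and (9) its modulus is at least $c\kappa^2\tau^k$. Since $|g_{\alpha_*}|\le1/s$, some coefficient of $p$ has modulus at least $c\kappa^2(\tau s)^k/k$.

Factor $u\,p(u)=p_0\prod_i(u-z_i)$, with at most $k$ roots. Every coefficient is bounded by $|p_0|\prod_i(1+|z_i|)$. Let $\theta'=N^{-2k-6}$. If $|u|\le1$ and $|u-z_i|\ge\theta'$, then $1+|z_i|\le3|u-z_i|/\theta'$. Thus, at distance at least $\theta'$ from all the roots,
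$$|u\,p(u)|\ge c\kappa^2k^{-1}(\tau s\theta'/3)^k .$$
Together with (10) this would give, for large $N$,
$$\kappa^2\ge ck^{-2}(\tau s\theta'/6)^k\ge N^{-k(2k+28d+16)}\ge N^{-24dk^2},$$
which contradicts $\kappa^2=N^{-26dk^2}$.

Hence $\mathcal B$ occupies length at most $2k\theta'$ in each interval, and $\mathbb P(\mathcal B)\le Ck\theta'/s\le CN^{-2k-2}$. There are at most $N$ sites $y$ and $(2N+1)^k\le N^{2k}$ vectors $\nu$. By Step 3, any violation of (6) on $\mathcal S'$ lies in one of these events $\mathcal B$. Their total probability is at most $C/N$. ∎

### Barriers

For large $T$ choose
$$r=\Big\lceil\Big(\frac{\ln T}{\ln\ln T}\Big)^{1/3}\Big\rceil,\qquad k=2r+2,\qquad\ell=\lceil(\ln T)^2\rceil,\qquad L=k\ell,$$
$$R=(\ln T)^5,\qquad N=\lceil(3R)^d\rceil,\qquad\delta=\kappa^4=N^{-52dk^2},\qquad\varepsilon=e^{-(\ln T)^{3/2}} .$$
Then $6\ln(1/\delta)=(6240\,d^2+o(1))\Phi(T)$ and $k^2r\ln N\ge4\ln T$. Consequently,
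$$\rho_T\le\delta^6,\qquad\varepsilon\le\kappa,\qquad\delta^{3r}\le T^{-600d}. \tag{11}$$

Around a site $x_0$ consider the disjoint shells
$$A_j=\{x:\ \big||x-x_0|-3jL\big|\le L\},\qquad j=1,\dots,2\ell .$$
They and their neighboring sites lie in the cube $|x-x_0|\le R$, which has at most $N$ sites. Call a shell $A$ *good* if

- every mode of $h_A$ has a center $x_\alpha\in A$ such that $|\varphi_\alpha(x)|\le\varepsilon$ for $|x-x_\alpha|\ge\ell$, and
- the conclusion (6) of Proposition 1 holds.

Take for $x_\alpha$ a maximum point of $|\varphi_\alpha|$, so that $|\varphi_\alpha(x_\alpha)|\ge N^{-1/2}$. By (L) and Markov's inequality, the first condition fails with probability at most $CN^{5/2}\varepsilon^{-1}e^{-c\ell}$. The second fails with probability at most $C/N$. The sum is below $1/e$ for large $T$, and different shells are independent.

Let $\mathcal G_T$ be the event that every $x_0$ with $|x_0|\le T^2$ has a good shell. Its complement has probability at most $(2T^2+1)^de^{-2\ell}\le e^{-(\ln T)^2}$.

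**Proposition 2.** *Suppose $x_0$ has a good shell, and let $\eta(t)=\max_{|x-x_0|\le R}e_x(t)$. Let $t,t'\in[0,T]$, in either order. If $\eta\le\rho_T$ at all times between them, then*
$$e_{x_0}(t)\le N^2\eta(t')+\tfrac12\eta(t)+T^{-10d}. \tag{12}$$

*Proof.* Let $A=A_j$ be the good shell and $I$ the cube it encloses. Define the level $\lambda(x)=|x-x_0|-3jL$ and put $\lambda_\alpha=\lambda(x_\alpha)$. Levels of two sites differ by at most their distance.

The mode amplitudes are $a_\alpha=\langle\varphi_\alpha,\psi\rangle$ for the DDNLS and $a_\alpha=\langle\varphi_\alpha,\omega_\alpha q+ip\rangle/\sqrt{2\omega_\alpha}$ for the DKG. At the times considered, by (11),
$$|a_\alpha|^2\le b:=CN\eta\le\delta^5 .$$
We write $\simeq$ for equality up to an error at most $N^C\varepsilon$, with $C$ independent of $T$.

A real-valued polynomial in the variables $a_\alpha,\bar a_\alpha$ is called *even* if its coefficients are real and *odd* if they are imaginary. This is its parity under time reversal. We denote by $\|\cdot\|$ the sum of the moduli of its coefficients.

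*Step 1: the enclosed norm or energy.* Let $\Pi$ be the orthogonal projection onto the span of $\ell^2(I)$ and the modes with $\lambda_\alpha\le0$, and let $\Pi'=1-\Pi$. Put
$$Q=\sum_x|(\Pi\psi)_x|^2\ \ \text{(DDNLS)},\qquad Q=H_K(\Pi q,\Pi p)\ \ \text{(DKG)}.$$
The projection $\Pi$ leaves the values at $x_0$ and its neighbors unchanged and involves only sites of $I\cup A$. Hence
$$e_{x_0}\le Q\le CN\eta. \tag{13}$$
The equations of motion give, respectively,
$$\dot Q=2\operatorname{Im}\langle\Pi\psi,h\Pi'\psi\rangle+2\beta\sum_x|\psi_x|^2\operatorname{Im}\big[\overline{(\Pi\psi)_x}\,(\Pi'\psi)_x\big],$$
$$\dot Q=-W^{-1}\langle\Pi p,h\Pi'q\rangle+\sum_x(\Pi p)_x\big[(\Pi q)_x^3-q_x^3\big].$$

By localization, $(\Pi'\psi)_x\simeq0$ when $\lambda(x)\le-\ell$, and $(\Pi\psi)_x\simeq0$ when $\lambda(x)\ge\ell$. These relations are exact for $x\notin A$, and they hold equally for $q$ and $p$.

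Since $\Pi$ commutes with $h$ once the bonds across the boundary of $A$ are removed, only those bonds contribute to the quadratic terms. Those terms are therefore $\simeq0$. In the quartic terms we may keep only the sites with $|\lambda(x)|<\ell$, and then only the modes with $|\lambda_\alpha|\le2\ell$. Thus
$$\dot Q\simeq f_1,$$
where $f_1$ is an odd homogeneous quartic polynomial in those modes, with $\|f_1\|\le CN^5\le\delta^{-1}$.

*Step 2: the mode equations.* A mode with $|\lambda_\alpha|\le L-2\ell$ is at most $\varepsilon$ within distance $5$ of the complement of $A$. It is therefore interior, and it obeys
$$i\dot a_\alpha\simeq\omega_\alpha a_\alpha+\mathcal C_\alpha. \tag{14}$$
Here $\mathcal C_\alpha$ is a cubic polynomial. Its coefficients are bounded real multiples of the overlaps $\sum_x\varphi_\alpha\varphi_{\gamma_1}\varphi_{\gamma_2}\varphi_{\gamma_3}$, which have modulus at most one. An overlap is at most $\varepsilon$ if $|\lambda_{\gamma_i}-\lambda_\alpha|>2\ell$ for some $i$. We drop all such terms from $\mathcal C_\alpha$, and (14) remains valid.

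Define
$$\mathcal L_0=-i\sum_\alpha\omega_\alpha\big(a_\alpha\partial_{a_\alpha}-\bar a_\alpha\partial_{\bar a_\alpha}\big),\qquad\mathcal L_1=-i\sum_\alpha\big(\mathcal C_\alpha\partial_{a_\alpha}-\overline{\mathcal C_\alpha}\,\partial_{\bar a_\alpha}\big).$$
The operator $\mathcal L_1$ maps even polynomials to odd ones, raises the degree by two, and extends the range of levels by at most $2\ell$. For degrees up to $k$ it satisfies $\|\mathcal L_1u\|\le CkN^3\|u\|\le\delta^{-1}\|u\|$.

*Step 3: correcting $Q$.* The operator $\mathcal L_0$ multiplies the monomial $a^\mu\bar a^{\mu'}$ by $-i(\mu-\mu')\cdot\omega$. An odd polynomial has no term with $\mu=\mu'$, because its coefficient would be both real and imaginary. Hence, if $f$ is odd, has degree at most $k$ and involves only interior modes, termwise division and (6) give an even solution of $\mathcal L_0u=-f$ with $\|u\|\le\|f\|/\delta$.

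Define successively
$$\mathcal L_0u_j=-f_j,\qquad f_{j+1}=\mathcal L_1u_j,\qquad j=1,\dots,r .$$
By induction, $f_j$ is odd, is homogeneous of degree $2j+2$, and involves only modes with $|\lambda_\alpha|\le2j\ell$. Every step is allowed, because $2r+2=k$ and $2r\ell=L-2\ell$. Moreover, $\|f_j\|\le\delta^{1-2j}$ and $\|u_j\|\le\delta^{-2j}$.

Put $U=\sum_{j\le r}u_j$. Since $b/\delta^2\le\delta^3$,
$$|U|\le b\sum_{j\ge1}\delta^{3j}\le\eta/2,\qquad|f_{r+1}|\le\delta^{3r}.$$
The moduli of the first derivatives of $u_j$ sum to at most $k\delta^{3j}\le1$, so the errors in (14) are not amplified. The sum telescopes:
$$\frac d{dt}(Q+U)\simeq f_1+\sum_{j=1}^r(f_{j+1}-f_j)=f_{r+1}.$$
Between $t'$ and $t$, the quantity $Q+U$ therefore changes by at most $T(\delta^{3r}+N^C\varepsilon)\le T^{-10d}$. Combining this with (13) and $|U|\le\eta/2$ gives (12). ∎

### Proof of the Theorem

We work on $\mathcal G_T$.

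(i) Suppose that $M(t')\le\rho_T^2$ and that $M$ reaches $\rho_T$ in $[0,T]$. Since $M$ is continuous, there is a time $t$ closest to $t'$ with $M(t)=\rho_T$. Between the two times $M\le\rho_T$. Choose $x_0$ with $e_{x_0}(t)=\rho_T$. By (4), $|x_0|\le T^2$, so Proposition 2 gives
$$\rho_T\le N^2\rho_T^2+\tfrac12\rho_T+T^{-10d}.$$
This is false for large $T$.

(ii) Let
$$M_j=\sup\{e_x(t):\ 0\le t\le T,\ \operatorname{dist}(x,\mathcal H_T)>jR\},$$
so that $M_j\le M_0\le\rho_T$. Take $x_0$ at distance more than $(j+1)R$ from $\mathcal H_T$. Then $\eta(0)=0$ and $\eta(t)\le M_j$ on $[0,T]$. Use (12) with $t'=0$ if $|x_0|\le T^2$, and (4) otherwise. This gives
$$M_{j+1}\le\tfrac12M_j+T^{-10d}.$$
For $j=\lfloor(\ln T)^2\rfloor$ we obtain $M_j\le2^{-j}+2T^{-10d}\le T^{-9d}$, and $jR\le(\ln T)^7$. ∎

## IV. Conclusions

Whenever the linear lattice satisfies (L), a compact DKG or DDNLS wave packet cannot dilute as a power of time. Almost surely $\ln P(t)/\ln t\to0$, in every dimension and at every energy. The bound depends only on $d$, while the model and its parameters affect only the time from which it holds.

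The scenario of [3], in which $P\sim m_2^{d/2}$ and $a_m>0$, is therefore at most an intermediate regime. Its underlying law $D\sim n^4$ also fails at low density. According to that law, a uniformly excited cube of side $w$ and unit norm widens by any fixed factor in a time of order $w^{2+4d}$. By Corollary 3, with probability tending to one, this takes longer than any power of $w$.

These results have three limits.

- For $d=2$ they are unconditional at strong disorder. At the values $9\le W\le14$ simulated in [4] they rest on (L), which is expected there [18] but, to our knowledge, not proved. A recent preprint [19] reports pure point spectrum for all $W$ in two dimensions, without asserting exponential localization.
- Our constants are large, and the bounds say nothing at $t\le10^8$. They do not conflict with the data of [4], only with the extrapolation of that scenario to infinite time. We do not determine the decay of the Lyapunov exponent measured there.
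- We have no unconditional sub-power-law bound on $m_2$ for all times. Corollary 2 leaves one mechanism for power-law growth: concentrations of density $t^{-o(1)}$ appearing at power-law distances, as for the wandering packets discussed by Aubry [20]. Whether this occurs remains open.
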